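\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{pb}[teo]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}

\begin{document}

\title{Adjoint symplectic structures of algebraic surfaces\\ and Lefschetz fibrations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a closed symplectic $4$-manifold with $b^+>1$, the line of classes $[\omega]+tK$ lifts to a path of symplectic forms until an exceptional sphere collapses. We show that this lift is unique up to isotopy. In particular, up to symplectomorphism, the K\"ahler--Ricci flow on a compact surface depends only on the initial symplectic form, and not on the complex structure.

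We apply this to a question of Catanese and Wajnryb. Two surfaces with ample canonical class and isomorphic Lefschetz fibrations are symplectomorphic for the K\"ahler classes $K+tF$, for every $t>0$. They become canonically symplectomorphic after any base change that is ramified, and only over smooth fibres. The limiting case $t=0$ is not settled.
\end{abstract}

\section{Introduction}

Catanese \cite{Ca} attached to every minimal surface of general type a symplectic form in its canonical class, unique up to symplectomorphism. He showed that this structure does not determine the deformation type.

Catanese and Wajnryb \cite{CW} then obtained diffeomorphisms between simply connected surfaces of different deformation types by comparing Lefschetz fibrations. In their Section 6 they suggest that a Lefschetz fibration should determine a symplectic structure in its relative canonical class. They also ask whether equivalent fibrations over $\PP^1$ have symplectomorphic canonical structures.

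By Thurston and Gompf \cite{G2}, a fibration determines a symplectic form once the area of the base is very large. The difficulty is to come back from there to a prescribed cohomology class. For $b^+=1$ this can be done: cohomologous forms joined by a path of symplectic forms are then isotopic (McDuff \cite{M2}, Li and Liu \cite[Prop.~4.11]{LL}).

For surfaces with $p_g>0$ no such theorem is known; see \cite{LN} for the state of the uniqueness problem for K\"ahler forms. The recent proof by Akhmedov, Auroux and Katzarkov \cite{AAK} that the two families of Horikawa surfaces are canonically symplectomorphic uses Lagrangian discs constructed for those surfaces.

We prove that, for all $b^+$, deformation implies isotopy in the direction of the canonical class. All manifolds are closed and connected, and we identify homology with cohomology.

\begin{df}
A \emph{deformation} is a path of symplectic forms. An \emph{isotopy} is a deformation with constant cohomology class. For a symplectic $4$-manifold $(X,\omega)$, let $K$ be the canonical class and let $\E$ be the set of classes of embedded symplectic spheres of square $-1$.
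\end{df}

Both $K$ and $\E$ are invariant under deformation \cite{M1}. By Moser's theorem, isotopic forms differ by a diffeomorphism isotopic to the identity.

\begin{teo}\label{flow}
Let $(X,\omega)$ be a symplectic $4$-manifold with $b^+>1$. Set $\tau=\min_{E\in\E}[\omega]\cdot E$, with $\tau=\infty$ if $\E$ is empty.

a) Let $T\ge0$. A deformation $(\omega_t)_{0\le t\le T}$ with $\omega_0=\omega$ and $[\omega_t]=[\omega]+tK$ exists if and only if $T<\tau$.

b) Let $(\eta_u)_{0\le u\le1}$ be a deformation on $X$ with canonical class $K$, such that
\[
[\eta_u]=a-\kappa(u)K,\qquad \kappa\ge0,\qquad \kappa(0)=\kappa(1)=0 .
\]
Then $\eta_0$ and $\eta_1$ are isotopic.

c) The isotopy class of $\omega_T$ in a) depends only on $T$ and on the isotopy class of $\omega$.
\end{teo}

Up to a normalization of time, the classes in a) are those of the K\"ahler--Ricci flow, and of the symplectic curvature flow of Streets and Tian \cite{ST}. So the isotopy classes produced by these flows do not depend on the initial complex or almost complex structure. For complex surfaces the statement is as follows.

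\begin{teo}\label{kahler}
Let $\varphi:(S,\omega)\to(S',\omega')$ be a symplectomorphism of compact K\"ahler surfaces, and let $t\ge 0$. Let $\eta$, $\eta'$ be K\"ahler forms in the classes $[\omega]+tK_S$ and $[\omega']+tK_{S'}$. Then $\varphi$ is isotopic to a symplectomorphism $(S,\eta)\to(S',\eta')$.
\end{teo}

We turn to fibrations. The terms used below are defined in Section 2, and $F$ is the class of a fibre.

\begin{teo}\label{fib}
Let $f:X\to B$ be a stable Lefschetz fibration with $b^+(X)>1$. Set $t_0=\max_{E\in\E}1/(F\cdot E)$, with $t_0=0$ if $\E$ is empty. Then $0\le t_0\le1$.

For every $t>t_0$ there is exactly one isotopy class of symplectic forms in the class $K+tF$ that can be deformed to a fibred form through classes in $K+[t,\infty)F$. It contains every fibred form of class $K+tF$.
\end{teo}

For $B=\PP^1$ and $t=2$ this is a symplectic structure in the relative canonical class, depending only on the smooth fibration, as anticipated in \cite{CW}. The fibration need not be holomorphic.

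\begin{teo}\label{cw}
Let $S\to B$ and $S'\to B'$ be holomorphic Lefschetz fibrations on surfaces with ample canonical class, which are isomorphic as smooth fibrations.

a) For every $t>0$, K\"ahler forms in the classes $K_S+tF$ and $K_{S'}+tF'$ are symplectomorphic. If $p_g=0$, this holds also for $t=0$.

b) Let $\tilde B\to B$ be a connected branched covering whose branch locus is nonempty and contains no critical value. Let $\tilde B'\to B'$ be the corresponding covering of $B'$. Then $S\times_B\tilde B$ and $S'\times_{B'}\tilde B'$, with their canonical symplectic structures, are symplectomorphic.
\end{teo}

Thus one double covering branched at two points suffices to obtain a positive answer to the question of \cite{CW}. The question itself is the case $t=0$ of a). For $p_g>0$ we do not settle it.

\begin{oss}
The tools are known ones. Inflation is due to Lalonde and McDuff, and its use for straightening deformations to McDuff \cite{M2}. A related argument for ruled surfaces appears in \cite{HI}. The curves along which we inflate are those of Taubes. That they allow one to add $K$ to a symplectic class, which is Theorem \ref{flow} a), is known to experts (compare \cite{Li}). Our contribution is the uniqueness statement and its consequences. The point is that increasing the area of the base is, after rescaling, the same as \emph{subtracting} a multiple of $K$, and Taubes' curves can undo this.
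\end{oss}

\section{A digression on fibrations, and a problem.}

A \emph{Lefschetz fibration} is a map $f:X\to B$ from an oriented $4$-manifold onto an oriented surface, with connected fibres, given near each critical point by $z_1^2+z_2^2$ in oriented complex charts. A fibre may contain several critical points. An \emph{isomorphism} is a pair of orientation preserving diffeomorphisms, of the total spaces and of the bases, commuting with the projections.

\begin{df}
An almost complex structure $J$ inducing the orientation of $X$ is \emph{adapted} if it is integrable near the critical points, and $f$ is $(J,j)$-holomorphic for some complex structure $j$ inducing the orientation of $B$. A symplectic form is \emph{fibred} if it tames an adapted $J$. The fibration is \emph{stable} if its fibres are stable curves of genus at least $2$. Equivalently, the canonical class $K$ of an adapted $J$ is positive on every component of every fibre.
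\end{df}

For a holomorphic fibration, every K\"ahler form is fibred. The next lemma is essentially due to Thurston and Gompf. We include the proof because we need to keep track of the cohomology classes.

\begin{lem}\label{thurston}
Let $f$ be stable and $t\in\R$. The set of fibred forms with class in $K+[t,\infty)F$ is nonempty and path connected.
\end{lem}

\begin{proof}
First, all adapted structures agree at a critical point $p$. Indeed, the Hessian $H:T_pX\times T_pX\to T_{f(p)}B$ is intrinsic. Fix an adapted $J$ and a $j$-holomorphic coordinate $z$ at $f(p)$. For a nonzero covector $\lambda=\alpha\,dz+\beta\,d\bar z$, the complexified form $\lambda\circ H$ is $\alpha q\oplus\beta\bar q$ on $T^{1,0}\oplus T^{0,1}$, with $q$ nondegenerate. It is degenerate exactly when $\alpha\beta=0$. So $H$ and the orientation of $B$ determine the line $\C\,dz$, and hence the kernel $T^{0,1}$ of $dz\circ H$.

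Let $\mathcal P$ be the set of closed $2$-forms $\eta$ with $\eta(v,Jv)>0$ for all nonzero $v\in\ker df$. By the above, $\mathcal P$ does not depend on the adapted $J$. It contains all fibred forms. It also contains a representative of every class that is positive on all components of fibres \cite{G2}, in particular of $K$.

Let $\sigma$ be an area form on $B$ of total area $1$. For adapted $J$, the function $f^*\sigma(v,Jv)$ is nonnegative and vanishes exactly on $\ker df$. By compactness of the unit tangent bundle, for $\eta\in\mathcal P$ the form $\eta+Nf^*\sigma$ tames $J$ for all large $N$. This proves nonemptiness.

Now let $\omega_0,\omega_1$ belong to our set and tame adapted structures $J_0,J_1$. The form $\omega_i+sf^*\sigma$ tames $J_i$ for all $s\ge0$. For large $N$, both $\omega_0+Nf^*\sigma$ and $\omega_1+Nf^*\sigma$ tame $J_1$, and so does the segment between them. These three segments form the required path.
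\end{proof}

In Theorem \ref{fib}, the set $\E$ is the one belonging to the deformation class of these forms.

\begin{oss}
The bound $t_0$ cannot be improved in general. If $\E\ne\emptyset$, then $K+t_0F$ vanishes on an exceptional sphere. For the product $\Sigma_g\times T^2\to T^2$ one has $t_0=0$ and $K^2=0$.
\end{oss}

\begin{pb}
Does Theorem \ref{cw} a) hold for $t=0$ when $p_g>0$?
\end{pb}

Our proof inflates by an amount of order $1/t$, so it gives nothing in the limit. By Lemma \ref{thurston}, a counterexample would consist of two cohomologous, deformation equivalent K\"ahler forms on a $4$-manifold that are not symplectomorphic.

\section{Proofs of the theorems.}

We first recall inflation, in the form in which we need it.

\begin{lem}[Lalonde--McDuff, see \cite{M2}]\label{infl}
Let $Z\subset(X,\omega)$ be a connected embedded symplectic surface, with $k=Z^2\ge-1$ and area $\alpha$. There is a closed form $\rho$ of class $[Z]$, supported in any given neighbourhood of $Z$, with the following property. If $k\ge0$, then $\omega+c\rho$ is symplectic for all $c\ge0$. If $k=-1$, it is symplectic for $0\le c<\alpha$. For a smooth path $(\omega_s,Z_s)$, the forms $\rho_s$ can be chosen to depend smoothly on $s$.
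\end{lem}

\begin{proof}
Write $\omega_Z$ for the pull-back of $\omega|_Z$ to the normal bundle. Choose a connection form $\theta$ of period $1$ with $d\theta=-(k/\alpha)\omega_Z$. By the symplectic neighbourhood theorem, which holds with parameters, $\omega=\omega_Z+d(r\theta)$ on a disc bundle $\{r<\delta\}$, where $r$ is $\pi$ times the squared norm.

Let $h(r)$ be nonincreasing, equal to $1$ near $0$ and to $0$ near $\delta$. Set $\rho=-d(h\theta)$. This form extends smoothly over $Z$ and has integral $1$ on the normal discs. Moreover
\begin{equation}\label{model}
\omega+c\rho=\Big(1-\frac{kr}{\alpha}+\frac{ckh}{\alpha}\Big)\omega_Z+(1-ch')\,dr\wedge\theta .
\end{equation}
Both coefficients are positive in the stated range.
\end{proof}

The admissible functions $h$ form a convex set. So the support of $\rho$ can be shrunk at will by an isotopy of $\omega+c\rho$.

Assume now that $b^+>1$, and put $d(A)=A^2-K\cdot A$. For generic compatible $J$, Taubes' invariant $Gr(K)$ counts collections of disjoint embedded connected $J$-curves with $d=0$ and total class $K$. Only tori of square zero may have multiplicity greater than one.

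Group these collections according to the classes of their components, putting together the tori whose real classes are proportional. Then $Gr(K)$ becomes a sum of products. Each factor is either the signed count of connected curves in one class of nonzero square, or a weighted count of tori on one ray. Each factor is a deformation invariant (\cite[Section 5]{T1}; see also \cite{IP}). Since $Gr(K)=\pm1$ by \cite{T2}, one of the products is nonzero. This gives the following statement.

\begin{teo}[Taubes]\label{taubes}
One can write $K=A_1+\dots+A_n$, with $n\ge0$, $d(A_i)=0$ and $A_i\cdot A_j=0$ for $i\ne j$, where each $A=A_i$ is of one of the following types. The properties hold for every deformation of $\omega$ and generic compatible $J$.

i) $A\in\E$.

ii) $A^2>0$, and the signed count of connected embedded $J$-curves of class $A$ is nonzero.

iii) $A^2=0$, and there is an embedded $J$-holomorphic torus whose real class lies in $(0,1]\cdot A$.
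\end{teo}

For generic $J$, and along generic paths of $J$, every $E\in\E$ is represented by a unique embedded $J$-sphere, which varies smoothly \cite{M1}. Since $K\cdot E=-1$, positivity of intersections shows that $E$ is one of the $A_i$. So $\E$ is finite, and its elements are orthogonal to each other and to the classes of types ii) and iii).

A simple $J$-curve of class $C$ and genus $g$ has index $2(g-1-K\cdot C)$. By adjunction this equals $d(C)-2\delta$, where $\delta\ge0$ vanishes exactly for embedded curves. Call $J$ \emph{good} if all simple $J$-curves have nonnegative index. Since the index is even, \emph{every} member of a generic path is good. The following count is standard.

\begin{lem}\label{limit}
Let $J$ be good, and let $Z$ be a nonzero effective $J$-holomorphic cycle whose class $A$ is orthogonal to $\E$. Then $d(A)\ge0$. If $d(A)=0$ and $Z$ is connected, then $Z$ is a multiple of one embedded curve. This curve is a torus if $A^2=0$, and the multiplicity is $1$ if $A^2>0$.
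\end{lem}

\begin{proof}
Every simple curve $C$ satisfies $C^2\ge K\cdot C$ and $C^2+K\cdot C\ge-2$. So either $C^2\ge0$, or $C$ is an exceptional sphere. Write $A=D+\sum n_lE_l$ with $E_l\in\E$, where $D=\sum m_jC_j$ and the $C_j$ are distinct simple curves with $C_j^2\ge0$. From $A\cdot E_l=0$ we get $D\cdot E_l=n_l$. Therefore
\begin{align*}
d(A)={}&\sum m_j\,d(C_j)+\sum(m_j^2-m_j)C_j^2\\
&+2\sum_{j<k}m_jm_k\,C_j\cdot C_k+\sum(n_l^2+n_l).
\end{align*}
All terms are nonnegative. If they all vanish, there are no exceptional spheres, and the $C_j$ are disjoint with $d(C_j)=0$, hence embedded. The remaining claims follow from the second sum and from adjunction.
\end{proof}

The main step is to add $K$ to a whole path of forms. Paths may be piecewise smooth, since they can be smoothed by reparametrization.

\begin{prop}\label{key}
Let $(\eta_u)_{0\le u\le1}$ be a deformation on $X$, with $b^+>1$. Let $\kappa\ge0$ be a smooth function with $\kappa(0)=\kappa(1)=0$ and $\kappa(u)<[\eta_u]\cdot E$ for all $u$ and all $E\in\E$. Then there are a path $u(s)$ in $[0,1]$ from $0$ to $1$, and a deformation $\eta'_s$ from $\eta_0$ to $\eta_1$, such that
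\[
[\eta'_s]=[\eta_{u(s)}]+\kappa(u(s))\,K .
\]
\end{prop}

\begin{proof}
It suffices to prove the statement with $K$ replaced by one class $A=A_i$. We then apply it to $A_1,\dots,A_n$ in turn, each time to the path just obtained. By orthogonality, the area of a class $E\in\E$ does not change before its own turn.

Choose a generic path $J_u$ of $\eta_u$-compatible structures, with generic end points.

\medskip
\emph{Types i) and ii).} The pairs $(u,Z)$, with $Z$ a connected embedded $J_u$-curve of class $A$, form an oriented $1$-manifold with boundary over $u=0,1$. It is compact: for type i) this was recalled above, and for type ii) it follows from Gromov compactness and Lemma \ref{limit}. The signed count over $u=0$ is nonzero, so some component $(u(s),Z_s)$ runs from $u=0$ to $u=1$. With $\rho_s$ as in Lemma \ref{infl}, put
\[
\eta'_s=\eta_{u(s)}+\kappa(u(s))\rho_s .
\]

\emph{Type iii).} Here there need not be a continuous path of embedded tori, because a torus can converge to a multiple cover of another. Instead we pass from one torus to a disjoint one.

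Let $\T_u$ be the set of embedded $J_u$-tori with real class in $(0,1]\cdot A$. Only finitely many integral classes occur, and distinct members of $\T_u$ are disjoint. Gromov compactness and Lemma \ref{limit} have two consequences:
\begin{itemize}
\item $\T_u\ne\emptyset$ for every $u$, as one sees by approximating $J_u$ by generic structures;
\item if $v_m\to u$ and $T_m\in\T_{v_m}$, then a subsequence of the $T_m$ converges in the Hausdorff sense to a member of $\T_u$.
\end{itemize}

For each $u$, define a set $\mathcal Q_u$ of one or two disjoint $\eta_u$-symplectic tori. If $\T_u$ has at least two members, take two of them. If it has only one, take a nearby parallel copy disjoint from it, which exists because the normal bundle is trivial.

No member of $\T_u$ meets all members of $\mathcal Q_u$. So $u$ has a neighbourhood $I_u$ such that, for $v\in I_u$, the members of $\mathcal Q_u$ are $\eta_v$-symplectic, and every member of $\T_v$ is disjoint from at least one of them.

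Choose $0=v_0<\dots<v_N=1$ so that each $[v_{j-1},v_j]$ lies in some $I_{u_j}$, and pick $P_j\in\mathcal Q_{u_j}$. If $P$ is a symplectic torus of class $\lambda A$, let $\rho_P$ be $1/\lambda$ times the form of Lemma \ref{infl}, so that $[\rho_P]=A$. On $[v_{j-1},v_j]$ we use the forms $\eta_v+\kappa(v)\rho_{P_j}$, with $\rho_{P_j}$ depending smoothly on $v$.

It remains to join the two forms obtained at an interior point $v=v_j$. Pick $T\in\T_v$. There is a chain
\[
P_j,\ Q,\ T,\ Q',\ P_{j+1},\qquad Q\in\mathcal Q_{u_j},\quad Q'\in\mathcal Q_{u_{j+1}},
\]
of $\eta_v$-symplectic tori in which consecutive members are equal or disjoint. Omit consecutive repetitions. For two consecutive tori $P,P'$, shrink the supports of $\rho_P$ and $\rho_{P'}$ until they are disjoint. Then
\[
\eta_v+\kappa(v)\big((1-\mu)\rho_P+\mu\rho_{P'}\big),\qquad 0\le\mu\le1,
\]
is an isotopy. Inserting these isotopies, during which $u(s)$ is constant, gives the required path.
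\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
a) If the deformation exists, then $0<[\omega_T]\cdot E=[\omega]\cdot E-T$ for all $E\in\E$, so $T<\tau$.

Conversely, for generic $J$, Theorem \ref{taubes} gives embedded $J$-curves $Z_i$ of class $\lambda_iA_i$, with $\lambda_i=1$ for types i) and ii). They are disjoint, since the $A_i$ are orthogonal and the tori lie on different rays. Choose the forms $\rho_i$ of Lemma \ref{infl} with disjoint supports. Then $\omega+t\sum\rho_i/\lambda_i$ is symplectic for $0\le t<\tau$.

b) If $K=0$ in real cohomology, there is nothing to prove. Otherwise $\kappa$ is smooth. For $E\in\E$ we have
\[
[\eta_u]\cdot E=a\cdot E+\kappa(u)>\kappa(u),
\]
since $a=[\eta_0]$. So Proposition \ref{key} applies, and gives a deformation from $\eta_0$ to $\eta_1$ with constant class $a$.

c) Take two deformations as in a), with isotopic initial forms. Follow the first backwards, then the isotopy, then the second. This path satisfies the hypothesis of b) with $a=[\omega]+TK$.
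\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
Since $\varphi$ is a symplectomorphism, $\varphi^*K_{S'}=K_S$. The segment from $\eta$ to $\omega$ consists of K\"ahler forms on $S$. The segment from $\omega=\varphi^*\omega'$ to $\varphi^*\eta'$ consists of pull-backs of K\"ahler forms on $S'$. Together they form a deformation as in Theorem \ref{flow} b).

Hence $\eta$ and $\varphi^*\eta'$ are isotopic: by that theorem if $b^+>1$, and by the theorem of McDuff and Li--Liu if $b^+=1$. Moser's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
By Lemma \ref{thurston} there is a fibred form $\omega$ of class $K+sF$, with $s>0$ as large as we wish. For $E\in\E$ we have $sF\cdot E-1>0$. So $F\cdot E\ge1$, and $0\le t_0\le1$.

\emph{Existence.} Let $t>t_0$, take $s>t$, and put $T=s/t-1$. The inequality $t>1/(F\cdot E)$ says that $T<sF\cdot E-1=[\omega]\cdot E$. Let $(\omega_r)_{0\le r\le T}$ be given by Theorem \ref{flow} a). The form $\omega_r/(1+r)$ has class $K+\frac{s}{1+r}F$, which for $r=T$ is $K+tF$.

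\emph{Uniqueness.} By Lemma \ref{thurston}, two forms as in the statement are joined by a deformation $\xi_u$ with
\[
[\xi_u]=K+s(u)F,\qquad s(u)\ge t,\qquad s(0)=s(1)=t.
\]
Since $t>0$, we may rescale and put $\eta_u=\frac{t}{s(u)}\xi_u$. This path has the same end points, and
\begin{equation}\label{rescale}
[\eta_u]=(K+tF)-\Big(1-\frac{t}{s(u)}\Big)K .
\end{equation}
So Theorem \ref{flow} b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cw} a)]
Identify the two fibrations with one smooth fibration $f:X\to B$. Both complex structures are adapted, so the K\"ahler forms of both are fibred. The two canonical classes agree, since the argument of Lemma \ref{thurston} joins any two fibred forms by a deformation.

As $K$ is ample, $f$ is stable. Moreover $\E=\emptyset$, because a K\"ahler form of class $K$ would have area $-1$ on an exceptional sphere. So $t_0=0$. If $p_g>0$, then $b^+=2p_g+1>1$ and we apply Theorem \ref{fib}. If $p_g=0$, we apply Lemma \ref{thurston} and the theorem of McDuff and Li--Liu, for any $t\ge0$.
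\end{proof}

\section{Application to ramified base changes.}

We keep the notation of the last proof. To lift an isotopy to a branched covering, we need the branch fibres to remain symplectic.

\begin{lem}\label{rel}
Let $F_1,\dots,F_m$ be smooth fibres, and let $t>0$. Let $\omega_0,\omega_1$ be K\"ahler forms of class $K+tF$ for the two complex structures. Then they are joined by an isotopy $\omega_s$ for which all the $F_l$ are symplectic.
\end{lem}

\begin{proof}
Let $\eta_u$ be the path (\ref{rescale}) from $\omega_0$ to $\omega_1$ obtained from Lemma \ref{thurston}. It consists of fibred forms, so the $F_l$ are symplectic along it. Choose $\eta_u$-compatible structures $J_u$ for which the $F_l$ are holomorphic, and which are generic subject to this condition. Then all simple curves other than the $F_l$ have nonnegative index.

We claim that there is a path $(u(s),Z_s)$ from $u=0$ to $u=1$ of embedded $J_{u(s)}$-curves whose class is a positive multiple of $K$.

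\medskip
\emph{The case $p_g>0$.} Apply Gromov compactness to the curves of Theorem \ref{taubes}, letting $J$ tend to the complex structure of $S$. Each $A_i$ is then a positive multiple of an effective divisor class. Since $K$ is ample, $A_i^2=K\cdot A_i>0$. The $A_i$ are orthogonal, so the Hodge index theorem gives $n=1$. Thus $K$ itself is of type ii).

Write a $J_u$-cycle of class $K$ as $D+\sum\nu_lF_l$, where $D$ contains no $F_l$, and set $\nu=\sum\nu_l$. The computation in Lemma \ref{limit} applies to $D$ and gives
\[
0\le d(K-\nu F)=-\nu\,K\cdot F .
\]
Hence $\nu=0$. So the connected curves of class $K$ again form a compact $1$-manifold. Their signed count over $u=0$ is nonzero, because it is unchanged by a small unrestricted perturbation of $J_0$. The claim follows.

\medskip
\emph{The case $p_g=0$.} Here $b^+=1$ and $b_1=0$. For large $k$, the wall crossing formula shows that the signed count of connected embedded curves of class $kK$ through $d(kK)/2$ generic points is nonzero \cite{M2,LL}. Choose these points off the $F_l$.

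The part $D$ of a limit cycle passes through all the points. For a generic path, a simple curve of class $C$ passes through at most $d(C)/2$ of them. So the formula in Lemma \ref{limit} gives $d(D)\ge d(kK)$. On the other hand,
\[
d(kK-\nu F)=d(kK)-\nu(2k-1)K\cdot F .
\]
Hence $\nu=0$, and equality in that formula forces the connected cycle $D$ to be one embedded curve. The claim follows as before.

\medskip
Tangency to $F_l$ is a condition of real codimension $2$, and it is cut out transversally by perturbing $J_u$ away from the $F_l$ \cite[Section 6]{CM}. So we may assume that every $Z_s$ meets the $F_l$ transversally, and therefore positively.

We now inflate relative to the $F_l$, in the usual way (\cite[Lemma 2.3]{G1}; see \cite{MO} for families). After a symplectic isotopy of the $Z_s$, supported near the intersection points and smooth in $s$, the intersections are orthogonal. The normal form of Lemma \ref{infl} can then be chosen so that the $F_l$ meet the disc bundle in normal discs. By (\ref{model}), the inflated forms are positive on these discs. Inflating so as to add $(1-t/s(u))K$ to the class (\ref{rescale}) gives the required isotopy.
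\end{proof}

\begin{proof}[Proof of Theorem \ref{cw} b)]
After an isotopy of the given isomorphism, supported near smooth fibres, we may assume that the diffeomorphism of the bases is holomorphic near the branch points. Both base changes are then complex structures on one manifold $\tilde X=X\times_B\tilde B$. The projections $\pi:\tilde X\to X$ and $\tilde f:\tilde X\to\tilde B$ are holomorphic for each of them, with the corresponding structures on $X$ and $\tilde B$.

Let $n$ be the degree of $\tilde B\to B$, and let $r>0$ be the degree of its ramification divisor. Let $\tilde F$ be the class of a fibre of $\tilde f$. Since $\pi^*F=n\tilde F$, the canonical class of both structures is
\[
\tilde K=\pi^*K+r\tilde F=\pi^*\Big(K+\frac rn F\Big).
\]

Take the isotopy $\omega_s$ of Lemma \ref{rel}, for $t=r/n$ and the fibres over the branch points. Let $\xi$ be a $2$-form on $\tilde B$ of integral zero that is positive at the ramification points. Put
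\[
\tilde\omega_s=\pi^*\omega_s+\varepsilon\tilde f^*\xi .
\]
These forms have class $\tilde K$, and
\[
\tilde\omega_s^2=\pi^*(\omega_s^2)+2\varepsilon\,\pi^*\omega_s\wedge\tilde f^*\xi .
\]
The first term is nonnegative, and positive away from the ramification fibres. The second is positive near those fibres, because $\omega_s$ is positive on the branch fibres. By compactness, one small $\varepsilon>0$ makes all the $\tilde\omega_s$ symplectic.

For $s=0,1$, the form $\tilde\omega_s$ is of type $(1,1)$ for the respective complex structure. It has positive square everywhere and is positive on the smooth fibres, so it is K\"ahler. Thus $\tilde\omega_0$ and $\tilde\omega_1$ are the canonical symplectic structures of the two surfaces. By Moser's theorem they are symplectomorphic.
\end{proof}

\end{document}
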